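\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sP}{\mathscr{P}}
\DeclareMathOperator{\CL}{Cl}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Frob}{Frob}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{Kuroda's formula and units of norm $-1$ in multiquadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the real multiquadratic fields of degree $2^n$ and conductor at most $X$ that contain a unit of norm $-1$. For every $n$, their number is asymptotic to an explicit constant times $X(\log X)^{\beta-1}$, where $\beta=(2^n-1)/2^{2^{n-1}}$. The case $n=1$ is Stevenhagen's conjecture on the negative Pell equation, a theorem of Koymans and Pagano, of which we obtain a new proof. The case $n=2$ gives the distribution of Kuroda's unit index among the biquadratic fields whose quadratic subfields all have a unit of norm $-1$.
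\end{abstract}

\section{Introduction}

Our aim is to determine how often a real multiquadratic field has a unit of norm $-1$. This question is closely tied to Kuroda's class number formula \cite{Kuroda,Kubota,Wada}, which we recall first. Fix $n\geq1$, put $N=2^n$ and $G=C_2^n$, and let $K$ be a totally real field with Galois group $G$. Throughout, $\chi$ runs over the nontrivial characters $G\to\{\pm1\}$, and $K_\chi$ is the quadratic subfield attached to $\chi$. If $h$ denotes the $2$-part of the class number, then
\begin{equation}\label{eq:Kuroda}
h(K)=N^{1-N/2}\,Q(K)\prod_\chi h(K_\chi),\qquad Q(K)=\Bigl[\OO_K^\times:\prod_\chi\OO_{K_\chi}^\times\Bigr].
\end{equation}
A unit of norm $-1$ exists exactly when the narrow $2$-Hilbert class field of $K$ is totally real. Its existence determines $Q(K)$, as well as the $2$-adic Galois module structure of the units (Lemma~\ref{lem:Kuroda}).

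For $n=1$ the question is that of the negative Pell equation. Stevenhagen \cite{Ste} conjectured an asymptotic formula. After progress in \cite{FK,CKMP}, Koymans and Pagano \cite{KP} proved it by extending the method of Smith \cite{Smith}. They list as an open problem the statistics of the Galois module structure of units in biquadratic and more general abelian fields.

For $n=2$, a unit of norm $-1$ exists if and only if all three quadratic subfields have one and $Q(K)=2$ \cite{Kubota,DK}. Chan and Milovic \cite{CM} studied this event in the fields $\QQ(\sqrt d,\sqrt p)$, where $d$ is fixed with $t$ prime factors, the prime $p$ varies, and the quadratic subfields have narrow class groups of $4$-rank zero. They conjectured that it has density $2^{1-t}$, and they proved this when exactly one or two of the primes dividing $d$ are inert in $\QQ(\sqrt p)$. Dummit and Kisilevsky \cite{DK} gave infinite families of biquadratic examples. For general $n$, they asked whether it is even possible for every quadratic subfield to have a unit of norm $-1$. We know of no earlier asymptotic count for any $n\geq2$.

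We now fix notation. Let $\sP$ be the set of primes not congruent to $3$ modulo $4$. A multiquadratic field with a unit of norm $-1$ lies in $\QQ(\sqrt p:p\in\sP)$, because each of its quadratic subfields has such a unit. Let $\sF_r(X)$ be the set of subfields of this field that have degree $N$, conductor at most $X$, and exactly $r$ ramified primes. The discriminant of such a field is the $(N/2)$th power of its conductor, so the two orderings agree. Let $\sF_r^{\mathrm{sub}}(X)$ consist of those $K\in\sF_r(X)$ for which every $K_\chi$ has a unit of norm $-1$, and let $\sF_r^-(X)$ consist of those for which $K$ itself has one. Put
\[
\alpha=\prod_{j\geq1}(1+2^{-j})^{-1}=0.4194\ldots,\qquad \beta=\frac{N-1}{2^{N/2}}.
\]

\begin{theorem}\label{thm1}
For every $n\geq1$, the number of fields with Galois group $C_2^n$ and conductor at most $X$ that contain a unit of norm $-1$ is asymptotic to $c_nX(\log X)^{\beta-1}$, where
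\[
c_n=\frac{4^{N-n-1}(1-\alpha)^{N-1}}{|\mathrm{GL}_n(\FF_2)|\,\Gamma(\beta)}\Bigl(1+\frac\beta4\Bigr)\prod_p\Bigl(1-\frac1p\Bigr)^{\beta}\Bigl(1+\frac{2\beta\,\one_{p\equiv1\bmod4}}{p}\Bigr)
\]
and the product is taken in increasing order of $p$.
\end{theorem}

For $n=1,2,3,4$ the exponent $\beta$ is $1/2$, $3/4$, $7/16$, $15/256$. We deduce Theorem~\ref{thm1} from a finer statement.

\begin{theorem}\label{thm2}
Fix $n\geq 1$ and $A\geq1$. As $X\to\infty$, uniformly for $A^{-1}\log\log X\leq r\leq A\log\log X$,
\[
\frac{|\sF_r^{\mathrm{sub}}(X)|}{|\sF_r(X)|}\sim(1-\alpha)^{N-1}
\qquad\text{and}\qquad
\frac{|\sF_r^-(X)|}{|\sF_r^{\mathrm{sub}}(X)|}\sim4^{N-n-1}\,2^{-(N/2-1)r}.
\]
\end{theorem}

The first formula gives a quantitative answer to the question of Dummit and Kisilevsky. For $n=2$, the second says that $Q(K)=2$ for a proportion $2^{2-r}$ of the fields in $\sF_r^{\mathrm{sub}}(X)$. With $r=t+1$ this is the density predicted in \cite{CM}, here obtained with no condition on $4$-ranks. Our fields have many ramified primes, however, and we prove nothing about families in which only one prime varies.

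The idea of the proof is as follows. We detect the triviality of complex conjugation $c$ in the narrow class group by averaging $\psi(c)$ over its characters $\psi$. The genus characters contribute $2^{r-n}$, while \eqref{eq:Kuroda} shows that the class number has size about $2^{rN/2}$. This explains the exponent. The main term is exponentially small in $r$, so the other characters have to cancel very precisely. To prove that they do, we lift Frobenius elements \emph{at random} to the free group in Koch's presentation. The higher symbols that govern class groups then become functions defined on all tuples of primes, and the Cauchy--Schwarz inequality applies to them directly.

The idea of varying several primes in a box and reducing to Chebotarev's theorem is due to Smith \cite{Smith}. Koymans and Pagano \cite{KP} discovered that the infinite place and the symmetric part of the Artin pairings call for higher reciprocity laws and for cubes of smaller dimension. Section~\ref{sec:rec} and Case~3 of Proposition~\ref{prop:main} are our versions of those steps. The symbols we use are the arithmetic Milnor invariants of Morishita \cite{Mor}, and Koch's presentation is modelled as a random one in the heuristics of \cite{BE}. No result of \cite{Smith} or \cite{KP} is used.

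\section{The narrow class group of $K$}\label{sec:alg}

We write $\CL$ and $\CL^+$ for the $2$-parts of the class group and of the narrow class group. Let $K\in\sF_r(X)$ have set of ramified primes $S$. For $v\in S$, let $g_v\in G$ generate the inertia group; we call $g_v$ the \emph{colour} of $v$. Put $S_\chi=\{v\in S:\chi(g_v)=-1\}$, so that $\sum_\chi|S_\chi|=rN/2$. Let $c\in\CL^+(K)$ correspond to a complex conjugation, and put $C_N=4^{N-1}/N$.

\subsection{A consequence of Kuroda's formula}

The identity $\sum_\chi\sum_{g\in\ker\chi}g=N/2+(N/2-1)\sum_{g\in G}g$ in $\ZZ[G]$ shows that
\begin{equation}\label{eq:Brauer}
2^{n-1}\CL^+(K)\ \text{ lies in the image of }\ \textstyle\bigoplus_\chi\CL^+(K_\chi).
\end{equation}

\begin{lemma}\label{lem:Kuroda}
The field $K$ has a unit of norm $-1$ if and only if $c$ is trivial. In that case $\CL^+=\CL$ for $K$ and for all $K_\chi$, we have $Q(K)=2^{1-N}N^{N/2}$, and for every $k\geq0$
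\begin{equation}\label{eq:size}
|\CL(K)/2^{k+n}\CL(K)|\geq C_N^{-1}\,2^{rN/2}\prod_\chi|2\CL(K_\chi)/2^{k+1}\CL(K_\chi)|.
\end{equation}
Equality holds if $2^{k+1}\CL(K_\chi)=0$ for all $\chi$.
\end{lemma}

\begin{proof}
The signatures of units form an ideal of the local ring $\FF_2[G]$. This ideal is proper exactly when all units have norm $1$. The quotient by it is the kernel of $\CL^+(K)\to\CL(K)$, which is generated as a $G$-module by $c$. This proves the first assertion and the equality of class groups.

Let $\varepsilon$ be a unit of norm $-1$. The signature map $\OO_K^\times/(\OO_K^{\times})^2\to\FF_2[G]$ is onto, hence bijective. So $\varepsilon$ generates $\ZZ_2\otimes(\OO_K^\times/\{\pm1\})$, and a comparison of ranks identifies this module with $\ZZ_2[G]/(\sum g)$. The characters $\chi$ embed it in $\ZZ_2^{N-1}$ with index $N^{N/2-1}$. The norm of $\varepsilon$ to $K_\chi$ is, up to sign, an odd power of the fundamental unit, and it maps to $N/2$ times a standard basis vector. As $Q(K)$ is a power of $2$, we find $Q(K)=(N/2)^{N-1}N^{1-N/2}$.

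Genus theory gives $h(K_\chi)=2^{|S_\chi|-1}|2\CL(K_\chi)|$. Thus \eqref{eq:Kuroda} becomes
\[
h(K)=C_N^{-1}2^{rN/2}\prod_\chi|2\CL(K_\chi)|.
\]
Finally, $|2^{k+n}\CL(K)|\leq\prod_\chi|2^{k+1}\CL(K_\chi)|$ by \eqref{eq:Brauer}.
\end{proof}

\subsection{A random presentation}\label{sec:pres}

Let $\Sigma$ consist of $\infty$ and the primes of $\sP$ up to $X$. Let $\mathcal G$ be the Galois group of the maximal pro-$2$ extension of $\QQ$ unramified outside $\Sigma$. We write $[x,y]=xyx^{-1}y^{-1}$, and we denote the lower $2$-central series by superscripts $(m)$. Each local pro-$2$ Galois group has one defining relator:
\begin{itemize}
\item At an odd prime $p$, the generators are an inertia generator $\tau_p$ and a Frobenius $\sigma_p$. The relator is $\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}$.
\item At $2$, we take generators $\tau_\infty,\tau_2,\sigma_2$ dual to the square classes $-1,2,5$, with $\tau_\infty$ and $\tau_2$ in the inertia group. By the values of the Hilbert symbol, the relator is $\tau_\infty^2[\sigma_2,\tau_2]$ modulo the third term of the lower $2$-central series.
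\item At $\infty$, the generator is a complex conjugation $\sigma_\infty$. The relator is $\sigma_\infty^2$.
\end{itemize}
Note that $\tau_\infty$ is an inertia element at $2$; its subscript records that it is dual to $\sqrt{-1}$.

Map each local group to $\mathcal G$. The $\tau_v$, $v\in\Sigma$, are dual to the square classes of $-1$ and of the primes in $\Sigma$, so they generate $\mathcal G$ minimally. Let $F$ be the free pro-$2$ group on these symbols, and write $\mathcal G=F/\mathcal R$. Choose a lift $y_v\in F$ of each $\sigma_v$. Let $\rho_v\in\mathcal R$ be the local relator with $y_v$ in place of $\sigma_v$.

We make these choices randomly. For each odd $p$, we conjugate the map from the local group by an independent Haar-random element of $\mathcal G$. Given these conjugators, we choose the $y_p$ independently and uniformly among the lifts of the $\sigma_p$. The choices at $2$ and $\infty$ are arbitrary. Everything in this section holds for every outcome.

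\begin{lemma}\label{lem:Koch}
The $\rho_v$ generate $\mathcal R$ as a normal subgroup, and any one of them may be omitted. Moreover, the free pro-$2$ group on the $\tau_v$ and on new letters $\hat\rho_v$ contains an element $W$ that lies in the normal closure of the $\hat\rho_v$, has odd exponent sum in each $\hat\rho_v$, and becomes trivial under $\hat\rho_v\mapsto\rho_v$.
\end{lemma}

\begin{proof}
By Koch's theorem \cite[Chapter 11]{Koch}, $H^2(\mathcal G,\FF_2)$ injects into the sum of the local $H^2$ over $\Sigma$. Indeed, the obstruction is dual to the group of square classes that have even valuations and are squares at all places of $\Sigma$, and this group is trivial. Now $H^2(\mathcal G,\FF_2)$ is dual to $\mathcal R/\mathcal R^2[\mathcal R,F]$, and evaluation at $\rho_v$ is the local invariant at $v$. Hence the $\rho_v$ generate $\mathcal R$ normally. The local invariants sum to zero, so $\prod_v\rho_v\in\mathcal R^2[\mathcal R,F]$. This shows that any one relator can be omitted. Expressing this membership in terms of the $\tau_v$ and $\rho_v$ gives $W$.
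\end{proof}

Embed $F$ in the noncommutative power series ring $\ZZ_2\langle\langle T_v\rangle\rangle$ by $\tau_v=1+T_v$. For a word $u$ in the letters $v$, let $\langle y,u\rangle$ be the coefficient in $y$ of the corresponding monomial. Put
\[
\mu(vu)=\langle y_v,u\rangle .
\]
For distinct primes $v,v'$, the residue $L_{vv'}=\mu(vv')\bmod2$ is the Kronecker symbol $(v'/v)$, written additively. We put $L_{vv}=0$. The matrix $L$ is symmetric, and we say that $v$ and $v'$ are \emph{unlinked} if $L_{vv'}=0$. Since $3\bmod4$ does not occur, $\mu(v\infty)$ and $\mu(\infty v)$ are even for every prime $v\in\Sigma$.

We use two standard facts. The first, due to Koch \cite{Koch60}, is that
\begin{equation}\label{eq:Magnus}
F^{(m)}=F\cap(1+\mathfrak n^m),\qquad \mathfrak n=(2,T_v:v\in\Sigma).
\end{equation}
The second is Fox's formula. If $U$ is a crossed homomorphism from $F$ to a pro-$2$ module, then
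\begin{equation}\label{eq:Fox}
U(y)=\sum_{u=u_1\cdots u_l,\ l\geq1}\langle y,u\rangle\,(\tau_{u_1}-1)\cdots(\tau_{u_{l-1}}-1)\,U(\tau_{u_l}).
\end{equation}

\subsection{Characters and R\'edei matrices}\label{sec:Redei}

Let $\Pi$ be the quotient of $F$ obtained by killing $\tau_v$ for $v\notin S$ and $\tau_v^2$ for $v\in S$. Let $\Pi_0$ be the kernel of the map $\Pi\to G$, $\tau_v\mapsto g_v$.

We claim that $\CL^+(K)$ is the quotient of $\Pi_0^{\mathrm{ab}}$ by the conjugates of the $[y_v,\tau_v]$, $v\in S$. To see this, omit $\rho_\infty$ in Lemma~\ref{lem:Koch}. For odd $v$, the relator $\rho_v$ maps to $[y_v,\tau_v]$ in $\Pi$. At $2$, an extension is unramified over $K$ exactly when the local group acts through its quotient $\ZZ_2$ (if $2\notin S$) or $\ZZ_2\times C_2$ (if $2\in S$). In the second case this means that $\tau_\infty$, $\tau_2^2$ and $[y_2,\tau_2]$ act trivially. In both cases these conditions imply $\rho_2=1$. The claim follows, and $c$ is the image of $y_\infty$.

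Call a character $\psi$ of $\Pi_0$ \emph{closed} if it factors through $\CL^+(K)$. Put $\Phi_\psi=\psi(y_\infty)$ if $\psi$ is closed, and $\Phi_\psi=0$ otherwise. Fix $k\geq1$, consider only those $\psi$ of order dividing $2^{k+n}$, and put
\[
\mathcal T=\sum_\psi\Phi_\psi=|\CL^+(K)/2^{k+n}\CL^+(K)|\cdot\one\bigl(c\in2^{k+n}\CL^+(K)\bigr).
\]
There are $e^{O(r)}$ such $\psi$. The \emph{class} of $\psi$ is the least $m\geq1$ such that $\psi$ is trivial on $\Pi^{(m+1)}$. It is bounded in terms of $n$ and $k$. Since $\Pi$ is generated by involutions, $\Pi^{(m)}$ is also its lower central series. The characters of class $1$ are the $2^{r-n}$ genus characters, and for them $\Phi_\psi=1$.

We apply the same description to $K_\chi$. Let $\mathbf d\colon F\to\ZZ_2^{S_\chi}$ be the crossed homomorphism, for the action through $\chi$, that sends $\tau_v$ to the basis vector $e_v$ if $v\in S_\chi$ and to $0$ otherwise. It identifies the group $\Pi_0^{\mathrm{ab}}$ of $K_\chi$ with the lattice $P_\chi$ of vectors with coordinate sum zero. By \eqref{eq:Fox} we have $\mathbf d[y_v,\tau_v]=2R_v$, where the vector $R_v\in P_\chi$ has entries
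\begin{equation}\label{eq:R}
R_{vv'}=\sum_u(-2)^{|u|}\mu(vuv')+\one_{v=v'}\frac{\chi(y_v)-1}2 .
\end{equation}
Here $u$ runs over all words in $S_\chi$, including the empty word. Therefore $2\CL^+(K_\chi)\cong P_\chi/\langle R_v:v\in S_\chi\rangle$.

Fix an odd $v_\chi\in S_\chi$ (one will exist whenever we need it), and let $R_\chi$ be the matrix $(R_{vv'})$ with row and column $v_\chi$ deleted. Modulo $2$ it is the classical R\'edei matrix. It is symmetric modulo $2$, and its kernel modulo $2$ is
\[
V_\chi=\Bigl\{x\in\FF_2^{S_\chi}:\ x(v_\chi)=0,\ \sum_{v'\in S_\chi}L_{vv'}\bigl(x(v)+x(v')\bigr)=0\text{ for all }v\in S_\chi\Bigr\}.
\]

\subsection{Criterion for a unit of norm $-1$}

Put $\omega^+=\prod_\chi|\coker(R_\chi\bmod2^k)|^{-1}$. Put $\omega^-=\omega^+$ if all these cokernels are killed by $2^{k-1}$, and $\omega^-=0$ otherwise. Let $\mathcal N$ be the event that $K$ has a unit of norm $-1$.

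\begin{lemma}\label{lem:sandwich}
We have $C_N2^{-rN/2}\,\omega^-\mathcal T\leq\one_{\mathcal N}\leq C_N2^{-rN/2}\,\omega^+\mathcal T$.
\end{lemma}

\begin{proof}
The group $2\CL^+(K_\chi)$ is always a quotient of $\coker R_\chi$. We claim that the two are equal if $\mathcal N$ holds. Put $\mathcal M=\langle R_v:v\in S_\chi\rangle$. Omitting $\rho_{v_\chi}$ in Lemma~\ref{lem:Koch} shows that $2R_{v_\chi}$ lies in the span of the other $2R_v$ and of $\mathbf d\rho_\infty=2\,\mathbf dy_\infty$. If $\mathcal N$ holds, then $\mathbf dy_\infty\in2\mathcal M$. By Nakayama's lemma, $R_{v_\chi}$ is then a redundant generator of $\mathcal M$, which proves the claim. The upper bound now follows from \eqref{eq:size} and $\mathcal T\geq0$.

If $\omega^-\neq0$, then $2^k$ kills every $\CL^+(K_\chi)$, and so $2^{k+n}$ kills $\CL^+(K)$ by \eqref{eq:Brauer}. Hence $\mathcal T=0$ unless $\mathcal N$ holds, and in that case there is equality in \eqref{eq:size}.
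\end{proof}

\section{Cancellation in boxes}\label{sec:box}

Put $\ell=\log\log X$ and assume that $\ell/A\leq r\leq A\ell$. Implied constants may depend on $n$, $k$ and $A$, and $\eta$ denotes a positive constant that may change from line to line. A quantity is \emph{negligible} if it is $O_C(\exp(-\ell^C))$ for every $C$. A sum of $\exp(\ell^{O(1)})$ uniformly negligible terms is negligible.

\subsection{Construction of boxes}

Let $d$ be a constant, depending only on $n$ and $k$, that bounds the degrees of the fields arising in Proposition~\ref{prop:osc}. Let $A_1$ be a sufficiently large constant. For a Galois field $M$ of degree at most $d$, let $b(M)$ be the product of its odd ramified primes; its discriminant is $O(b(M)^d)$. We need the estimate
\begin{equation}\label{eq:Cheb}
\sum_{p\leq x}\vartheta(\Frob_p)\ll x\exp\bigl(-(\log x)^{1/3}\bigr)
\end{equation}
for the nontrivial faithful irreducible characters $\vartheta$ of $\mathrm{Gal}(M/\QQ)$. It is known in two situations.

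\begin{itemize}
\item By Lemke Oliver and Smith \cite[Definition 1.8 and Theorem 1.9]{LS}, applied with $\epsilon=1/(20d)$, there is a set of \emph{exceptional} fields, of which $O(Y^{1/10})$ have $b(M)\leq Y$, such that \eqref{eq:Cheb} holds for all other $M$ and all $x\geq(\log3b(M))^{O(1)}$.
\item For each fixed $C$, it holds whenever $b(M)\leq(\log x)^C$. This follows from the effective Chebotarev theorem \cite{LO}, together with the bounds of Stark \cite{Stark} and Siegel for exceptional zeros.
\end{itemize}

Put $D=\exp((\log X)^\delta)$. Here $\delta=\delta(X)\geq\ell^{-1/2}$ tends to $0$ so slowly that \eqref{eq:Cheb} holds for all $x\geq D$ and all $M$ with $b(M)\leq(\log X)^{2A_1}$. Note that $\exp(-(\log D)^{1/3})$ is negligible.

Cut the range beyond $D$ into consecutive intervals whose endpoints have ratio $1+(\log X)^{-A_1}$. A \emph{box} is a set $S$ of $r$ \emph{indices}, each of which is either a prime of $\sP$ not exceeding $D$ (a \emph{small} index) or one of these intervals (a \emph{large} index). Let $s$ be the number of small indices. A \emph{point} of the box assigns to each large index $v$ a prime $p_v\equiv1\bmod4$ in that interval. A \emph{colouring} assigns elements $g_v\neq1$, generating $G$, to the indices. A point and a colouring determine a field $K$, whose conductor depends only on the point. We use the notation of Section~\ref{sec:alg} with the index $v$ standing for the prime $p_v$.

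Let $\mathscr E$ be the set of integers $e>(\log X)^{A_1}$ that divide $b(M)$ for some exceptional $M$ with $b(M)\leq e^2$. It has $O(Y^{1/3})$ elements up to $Y$. Call a box \emph{good} if all its conductors are at most $X$, if $s\leq\ell/\sqrt{\log(1/\delta)}$, and if at most a proportion $D^{-1/3}$ of its conductors have a divisor in $\mathscr E$. In a good box, $s=o(r)$.

\begin{lemma}\label{lem:good}
Among the conductors of fields in $\sF_r(X)$, all but $O(X(\log X)^{-A_1/2})$ come from good boxes.
\end{lemma}

\begin{proof}
There are $O(X\ell(\log X)^{-A_1})$ conductors that have two prime factors in one interval or lie in a box reaching beyond $X$. The sum of $\delta^{-s}$ over all integers up to $X$, where $s$ counts the prime factors up to $D$, is at most $X\prod_{p\leq D}(1+1/(\delta p))\ll X(\log X)^2$. This disposes of the boxes with $s$ too large.

If a conductor has a divisor $e\in\mathscr E$ with $e\leq D$, then so do all conductors of its box, and there are $O(X(\log X)^{-2A_1/3})$ such integers. There are $O(XD^{-2/3})$ integers up to $X$ with a divisor $e\in\mathscr E$ exceeding $D$. So the remaining boxes that are not good have $O(XD^{-1/3})$ points in total.
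\end{proof}

\subsection{The basic estimate}

From now on we fix a good box and a colouring. The symbols $\EE$ and $\PP$ refer to a uniformly random point of the box together with the random choices of Section~\ref{sec:pres}. The group $\Pi$ and its characters do not depend on the point. Let $F_S$ be the free pro-$2$ group on the $\tau_v$ with $v\in S\cup\{2,\infty\}$. Each point gives a projection $F\to F_S$ that kills the other generators, and we keep the names $y_v$ and $\rho_v$ for the images.

Let $I$ be a set of $O(1)$ large indices. A function on the box is \emph{low} (for $I$) if, for each outcome of the random choices, it is determined by $\ell^{O(1)}$ bits, each of which is independent of at least one coordinate $p_v$ with $v\in I$. Call a word \emph{full} if it contains every letter of $I$. The value $\mu(w)$ depends only on the primes named in $w$. Hence any function of the $\mu(w)\bmod2^{O(1)}$, where $w$ runs over the words of bounded length that are not full, is low.

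\begin{prop}\label{prop:osc}
Let $q\in I$, and let $\pi\colon F_S\to\Gamma$ be a homomorphism to a $2$-group of bounded order with $\pi(\tau_q)=1$. Let $z\in F_S$ have even exponent sum in $\tau_\infty$, and suppose that $z$ becomes trivial when any one $\tau_v$ with $v\in I\setminus\{q\}$ is set equal to $1$. Let $\theta\colon\Gamma\to\mathbb C$ satisfy $|\theta|\leq1$, and suppose that left translation by $\pi(z)$ multiplies $\theta$ by a constant different from $1$. Then $\EE[H\,\theta(\pi(y_q))]$ is negligible for every low function $H$ with $|H|\leq1$.
\end{prop}

\begin{proof}
Splitting according to the values of the bits, we write $H$ as a sum of $\exp(\ell^{O(1)})$ products $\prod_{v\in I}h_v$, where $|h_v|\leq1$ and $h_v$ is independent of $p_v$. Apply the Cauchy--Schwarz inequality once for each $v\in I$. This removes the $h_v$, and it replaces each $p_v$ with $v\in I\setminus\{q\}$ by two independent copies $p_v^0,p_v^1$. We are left to show that
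\begin{equation}\label{eq:box}
\EE\,\bigl|\EE_{p}\,\tilde\theta(y_p)\bigr|^2,\qquad \tilde\theta=\prod_{\epsilon\in\{0,1\}^{I\setminus\{q\}}}\mathcal C^{|\epsilon|}\,\theta\circ\pi_\epsilon,
\end{equation}
is negligible. Here $p$ runs over the primes allowed for $p_q$, the operator $\mathcal C$ is complex conjugation, and $\pi_\epsilon\colon F\to\Gamma$ is $\pi$ composed with the projection that uses the primes $p_v^{\epsilon_v}$. The maps $\pi_\epsilon$ do not depend on $p$.

Outside a negligible set of tuples, $p_v^0\neq p_v^1$ for all $v$, and no choice of $\epsilon$ gives a product of primes with a divisor in $\mathscr E$. Fix such a tuple, and condition on the conjugators at its primes. Let $\tilde\pi\colon F\to\tilde\Gamma$ be the surjection whose components are the $\pi_\epsilon$ and the character of $\QQ(\sqrt{-1})$. Then $\tilde\Gamma/\tilde\pi(\mathcal R)$ is the Galois group of a field $M$ of bounded degree, ramified only at $2$, $\infty$ and the primes of the tuple. Neither $\tilde\pi(\mathcal R)$ nor the map $\mathcal G\to\mathrm{Gal}(M/\QQ)$ depends on the other conjugators, since killing the remaining $\tau_v$ kills all their conjugates.

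It follows that the $\tilde\pi(y_p)$ are independent as $p$ varies, and that each is a uniform lift of a uniform element of the Frobenius class of $p$ in $M$. So the expectation of $\tilde\theta(y_p)$ is $\bar\theta(\Frob_p)$ for a class function $\bar\theta$. Up to a negligible diagonal term, the conditional value of \eqref{eq:box} is $|\EE_p\bar\theta(\Frob_p)|^2$.

Let $z_0\in F$ be obtained from $z$ by using the primes $p_v^0$ and setting $\tau_q=1$. Then $\pi_0(z_0)=\pi(z)$, while $\pi_\epsilon(z_0)=1$ for $\epsilon\neq0$. Translation by $z_0$ therefore multiplies $\tilde\theta$ by a constant different from $1$. Since $z_0$ fixes $\sqrt{-1}$, the mean of $\bar\theta$ over $\mathrm{Gal}(M/\QQ(\sqrt{-1}))$ is zero.

It remains to check that \eqref{eq:Cheb} applies to every Galois subfield $M'$ of $M$. Suppose that $M'$ is exceptional with $b(M')>(\log X)^{2A_1}$. Whenever both $p_v^0$ and $p_v^1$ divide $b(M')$, remove the smaller one. The result is an element of $\mathscr E$ dividing the product of primes for some $\epsilon$, and this was excluded. Hence $\EE_p\bar\theta(\Frob_p)$ is negligible.
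\end{proof}

From now on $L$ denotes a fixed matrix, and $\one_L$ is the indicator of the points that have this matrix of symbols. The entries between two small indices are fixed by the box; we call the others \emph{free}. By quadratic reciprocity, a nontrivial character of the free entries is, for some large $q$, a nontrivial quadratic character of $y_q$ times a function independent of $p_q$. Proposition~\ref{prop:osc}, with $I=\{q\}$ and $z$ a suitable $\tau_v$, shows that the free entries are independent and uniform up to a negligible error.

\section{An upper bound}

The following bound holds for all colourings and all matrices $L$. We will use it to discard degenerate cases, for which the trivial bound is far too weak.

\begin{prop}\label{prop:upper}
We have $\EE[\one_L\one_{\mathcal N}]\leq e^{O(s+1)}2^{-(N/2-1)r}\,\EE[\one_L]$, up to a negligible error.
\end{prop}

\begin{proof}
Let $\Lambda=(\ZZ/N\ZZ)[G]$, a local ring with maximal ideal $\mathfrak m$, and fix $j_0$ with $\mathfrak m^{j_0}=0$. Let the Galois group act on $\Lambda$ through the product $\kappa$ of the map to $G$ and the cyclotomic character. Then $\kappa(\tau_v)=g_v$ for odd $v\in S$, and $\kappa(\tau_\infty)$ is an odd scalar.

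\emph{Reduction to counting cocycles.} Suppose that $\mathcal N$ holds. The classes in $K^\times/(K^{\times})^N$ with all valuations divisible by $N$ form a group that surjects onto $\CL(K)[N]$. By \eqref{eq:size} with $k=0$, this group has order $\gg2^{rN/2}$, and half of its elements have negative norm. By Kummer theory and Shapiro's lemma, these give distinct cocycles $U\colon\mathcal G\to\Lambda$, unramified outside $S\cup\{2,\infty\}$. Modulo $\mathfrak m$, such a $U$ is the character of $\QQ(\sqrt{-1})$, so $U(\tau_\infty)$ is a unit.

For odd $v\in S$ we have $U(\tau_v^2)=0$. Hence $U(\tau_v)=(1-g_v)t_v$, where $t_v$ is taken from a fixed set of representatives of $\Lambda_v=\Lambda/(1+g_v)$. Put $U_v(y)=U(y)+(\kappa(y)-1)t_v$. Then $U_v(\tau_v)=0$, and the relation $\rho_v$ says that
\begin{equation}\label{eq:test}
U_v(y_v)=0\quad\text{in }\Lambda_v .
\end{equation}
Call a colour \emph{common} if at least $j_0$ large indices have it, and reserve $j_0$ large indices of each common colour. Call the other large indices of common colour \emph{tested}. Only $s+O(1)$ indices are not tested. Any choice of the $t_v$, of $U(\tau_2)$ and of a unit $U(\tau_\infty)$ defines a cocycle on $F_S$. We have shown that $2^{rN/2}\one_{\mathcal N}$ is at most a constant times the number of choices that satisfy \eqref{eq:test} for all tested $v$.

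Detect \eqref{eq:test} by averaging over the additive characters $\zeta_v$ of $\Lambda_v$. For tested $v$, the normalizing factor $|\Lambda_v|^{-1}$ cancels the number of choices of $t_v$. At most $2^r$ tuples $(\zeta_v)$ are trivial on $\mathfrak m$ in every coordinate, and they account for the stated bound. It remains to show that $\EE[\one_L\prod_v\zeta_v(U_v(y_v))]$ is negligible for every other tuple. We expand $\one_L$ into characters of the free entries and treat one character at a time.

\emph{Cancellation.} Let $J$ be the ideal generated by the $g-1$ with $g$ common. Let $j\geq0$ be the largest integer such that some $\zeta_v$ is nontrivial on $J^j$.

If $j\geq1$, choose a tested $q$ and distinct reserved indices $b_1,\dots,b_j$ such that $\zeta_q$ is nontrivial on the ideal generated by $\prod_i(g_{b_i}-1)$. Put $I=\{q,b_1,\dots,b_j\}$ and $z'=[\tau_{b_j},[\dots,[\tau_{b_1},\tau_\infty]]]$. We have
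\[
U_q([\tau_b,\tau_\infty])=(1-\kappa(\tau_\infty))U_q(\tau_b)+(\kappa(\tau_b)-1)U_q(\tau_\infty).
\]
Since $U_q(\tau_b)\in(g_b-1)\Lambda$ for odd $b$, the element $U_q(z')$ is a unit times $\prod_i(g_{b_i}-1)$.

If $j=0$, choose $q$ with $\zeta_q$ nontrivial on $\mathfrak m$, and put $I=\{q\}$. Now $\zeta_q$ kills both $(1+g_q)$ and $(1-g_q)$, so it kills $2\Lambda$. It is therefore nontrivial on $(g_b-1)\Lambda$ for some $b\in S\setminus\{q\}$. Put $z'=[\tau_b,\tau_\infty]$, so that $U_q(z')$ is a unit times $g_b-1$ modulo $2$.

Conjugating $z'$ by $x$ multiplies $U_q(z')$ by $\kappa(x)$. These values span $\Lambda$, even if $x$ is not allowed to involve $\tau_q$. In both cases, then, some conjugate $z$ of $z'$ has $\zeta_q(U_q(z))\neq1$.

Expand each $U_v(y_v)$ by \eqref{eq:Fox}. Every letter of $u$ that belongs to $I$ contributes a factor in $J$. So words containing $j+1$ such letters are killed by $\zeta_v$. It follows that the factors with $v\neq q$ are low. It also follows that the factor with $v=q$ is a low function times its value with $\tau_q$ set equal to $1$. The character of the free entries is a low function times a quadratic character of $y_q$, which is trivial on $z$. Proposition~\ref{prop:osc} now applies, with $\Gamma=(\Lambda\rtimes\Lambda^\times)\times\{\pm1\}$.
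\end{proof}

\section{Reciprocity laws}\label{sec:rec}

Let $I$ be a set of $m\geq2$ large indices that are pairwise unlinked for $L$. We work on the points with matrix $L$. Call a function \emph{known} if it is determined by a low function together with the values $\mu(w)\bmod2$ for the permutations $w$ of $I$. Thus $\mu(w)\bmod2$ is known for every word of length at most $m$, and $\one_L$ is known. For functions with values in $\FF_2$, we write $f\approx f'$ if $f+f'$ is known.

For a permutation $w$ of $I$, let $\mu_1(w)$ be the second binary digit of $\mu(w)$. For any word $w$, let $\bar w$ be its reversal, and let $w^\circ$ be obtained by moving its last letter to the front. The next lemma is an arithmetic form of Milnor's cyclic symmetry \cite{Milnor}. For $m=2$, part (a) amounts to the reciprocity laws of Gauss and Scholz.

\begin{lemma}\label{lem:rec}
\emph{(a)} If $w$ is a permutation of $I$, then $\mu(w)+\mu(w^\circ)\bmod2$ is low, and
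\[
\mu_1(w)+\mu_1(w^\circ)\approx\mu(\infty w).
\]
\emph{(b)} Let $w$ be a full word of length $m+1$ in $S\cup\{\infty\}$. Then $\mu(w^\circ)\approx\mu(\bar w)$. If all letters of $w$ lie in $I\cup\{\infty\}$, then $\mu(w)\approx\mu(w^\circ)$. If instead $w$ arises by inserting a letter $a\in S\setminus I$ into a permutation $w'$ of $I$, then
\[
\mu(w)+\mu(w^\circ)\approx\sum_tL_{at}\,W_{w',t}.
\]
Here $t$ runs over the neighbours of $a$ in $w$, and the function $W_{w',t}$ depends on $w'$ and $t$ but not on $a$.
\end{lemma}

\begin{proof}
Take the coefficient of $w$ in the identity of Lemma~\ref{lem:Koch}. This gives
\begin{equation}\label{eq:W}
0=\sum\langle W,\hat w\rangle\prod_i\langle\rho_{t_i},u_i\rangle ,
\end{equation}
where the sum is over all ways of forming a word $\hat w$ by replacing one or more disjoint nonempty subwords $u_i$ of $w$ with letters $\hat\rho_{t_i}$. The coefficient $\langle W,\hat w\rangle$ is low unless every index of $I$ occurs in $\hat w$, with or without a hat. The coefficients $\langle W,\hat\rho_t\rangle$ are odd. For odd $t$ we have
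\begin{equation}\label{eq:rho}
\rho_t=(1+y_tT_ty_t^{-1})\,\tau_t^{-p_t},
\end{equation}
so $\langle\rho_t,u\rangle=0$ unless $t$ occurs in $u$. Note also that $\langle y^{-1},u\rangle+\langle y,u\rangle$ is a polynomial in the coefficients of $y$ at proper subwords of $u$.

(a) Work modulo $4$. The relator $\rho_2$ does not contribute, as it becomes trivial when $\tau_2$ and $\tau_\infty$ are killed. For $v\in I$, every $\langle\rho_t,v\rangle$ is divisible by $4$, because $p_v\equiv1\bmod4$ and $\mu(\infty v)$ is even. So in a nonzero term all $u_i$ have length at least $2$, and $\langle W,\hat w\rangle$ is low. The whole term is then low unless $u_1=w$. By \eqref{eq:rho} and $\rho_\infty=y_\infty^2$, the terms with $u_1=w$ show that
\[
a_1\mu(w^\circ)-a_2\mu(w)+2\mu(\infty w)\pmod4
\]
is low, where $a_1$ and $a_2$ are odd and low. This gives (a).

(b) Work modulo $2$, and put $Y_t=y_t-1$. We have $\rho_\infty=1+Y_\infty^2$, and the linear part of $Y_\infty$ is $T_\infty$. We also have $\rho_2=1+T_\infty^2+Y_2T_2+T_2Y_2$, up to monomials of degree at least $3$ in $T_\infty$, $T_2$ and $Y_2$. Together with \eqref{eq:rho}, this shows three things for every $t$. First, $\rho_t$ has no linear terms. Second, $\langle\rho_t,u\rangle$ is known when $|u|\leq m$. Third, $\langle\rho_t,w\rangle\approx\langle Y_tT_t+T_tY_t,w\rangle$. Summing the last relation over $t$, we see that the terms of \eqref{eq:W} with $u_1=w$ contribute $\mu(w^\circ)+\mu(w)$, up to a known function.

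Any other term is known unless $\hat w$ contains every index of $I$. In that case exactly one subword is replaced, it has the form $at$ or $ta$, and it is replaced by $\hat\rho_t$, where $t\in I$ and deleting $a$ from $w$ leaves a permutation $w'$ of $I$. The coefficient of this subword in $\rho_t$ is $\mu(ta)$ if $a\neq t$, and it is $0$ if $a=t$. It vanishes for $a\in I\cup\{\infty\}$, and it equals $L_{at}$ otherwise. The word $\hat w$ depends only on $w'$ and $t$, so we may take $W_{w',t}=\langle W,\hat w\rangle$.

Finally, the anti-automorphism $\tau_v\mapsto\tau_v^{-1}$ sends $y$ to $y^{-1}$ and $T_v$ to $-T_v+T_v^2-\cdots$. Hence $\langle y,u\rangle\equiv\langle y,\bar u\rangle\bmod2$, up to a polynomial in coefficients of $y$ at shorter words. Taking $y=y_t$, where $w=ut$, gives $\mu(w^\circ)\approx\mu(\bar w)$.
\end{proof}

Write $I=\{v_1,\dots,v_{m-1},q\}$, and define Lie polynomials over $\FF_2$ by
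\[
\lambda'=[T_{v_2},[\dots,[T_{v_{m-1}},T_q]]],\qquad\lambda=[T_{v_1},\lambda'],
\]
with $\lambda'=T_q$ if $m=2$. Consider the following $\FF_2$-valued variables: $\mu_1(w)$, for $w$ a permutation of $I$; and $\mu(w)$, for $w$ a full word of length $m+1$ in $I\cup\{\infty\}$ in which $q$ occurs once. For a linear form $\Theta$ in these variables, let $\Theta(\lambda)$ be its value at the assignment
\begin{equation}\label{eq:assign}
\mu_1(w)=\langle T_{v_1}\lambda',w\rangle,\qquad
\mu(w)=\begin{cases}\langle\lambda,w'\rangle&\text{if $w$ is a rotation of }\infty w',\\0&\text{if $w$ has a repeated letter.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:flip}
Suppose either that $\Theta(\lambda)=1$, or that $m=2$ and $\Theta$ is the sum of $\mu(v_1qv_1)$ and of variables involving $\infty$. Then $\EE[\one_LH(-1)^\Theta]$ is negligible for every known $H$ with $|H|\leq1$.
\end{lemma}

\begin{proof}
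Use the relations $\mu(w)\approx\mu(w^\circ)$ and $\mu_1(w)+\mu_1(w^\circ)\approx\mu(\infty w)$ to rotate $q$ to the front of every word. This gives $\Theta\approx\Theta'$, where $\Theta'$ involves only words beginning with $q$. By \eqref{eq:Magnus}, $\Theta'$ is a function of the image of $y_q$ in the quotient $\Gamma$ of $F_S$ by $F_S^{(m+1)}$ and by the $\tau_v$ with $v\notin\{v_1,\dots,v_{m-1},\infty\}$. By Lemma~\ref{lem:rec}(a), a known function is determined by a low function and by the image of $y_q$ in $\Gamma/\Gamma^{(m)}$. We split according to this image. By Proposition~\ref{prop:osc}, it now suffices to find a suitable $z\in F_S^{(m)}$ such that translation by $z$ adds $1$ to $\Theta'$.

In the first case take $z=[\tau_{v_{m-1}},[\dots,[\tau_{v_1},\tau_\infty]]]$. Translation by $z$ fixes each $\mu_1(qu)$, and it adds $\langle z,u\rangle$ to $\mu(qu)$ when $|u|=m$. Over $\FF_2$ and up to rotation of words, we have $x[x',x'']=[x',x]x''$. Applying this repeatedly turns $T_\infty\lambda$ into the leading term of $z-1$ times $T_q$. Hence the changes caused by $z$ are the values \eqref{eq:assign}, and $\Theta'$ changes by $\Theta'(\lambda)$. The assignment \eqref{eq:assign} satisfies the relations used above, because $\lambda=T_{v_1}\lambda'+\lambda'T_{v_1}$. Therefore $\Theta'(\lambda)=\Theta(\lambda)=1$.

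In the second case take $z=\tau_{v_1}^2$. It changes $\mu(qv_1v_1)$ and fixes the variables involving $\infty$.
\end{proof}

\section{The $4$-ranks of the quadratic subfields}\label{sec:four}

Call a colouring \emph{balanced} if every $g\neq1$ is the colour of at least $r/(2N)$ large indices. In this section and the next, we assume that the colouring is balanced. Let $m_0\geq k+1$ be a constant that bounds the class of every $\psi$. Call $L$ \emph{regular} if it has the following two properties.
\begin{enumerate}
\item[(R1)] From any $m_0+1$ sets, each consisting of at least $r/\log r$ large indices, one can choose distinct and pairwise unlinked representatives.
\item[(R2)] Let $Z'\subseteq Z\subseteq S$ with $Z'\neq\emptyset$ and $|Z|\leq s+N^2r/\log r$. Then for each colour there is a large index $q\notin Z$ of that colour with $\sum_{a\in Z'}L_{qa}=1$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
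The matrix $L$ is regular with probability $1-O(e^{-\eta r})$.
\end{lemma}

\begin{proof}
For (R2), there are $e^{o(r)}$ pairs $(Z,Z')$, and each fails with probability at most $N2^{-r/(2N)+o(r)}$. For (R1), let $V$ be a set of at least $r^{3/4}$ large indices. The probability that $\lceil\sqrt r\rceil$ given large indices outside $V$ are each unlinked to fewer than a third of $V$ is $O(\exp(-\eta r^{5/4}))$. By a union bound, we may assume that this never happens. Shrink the given sets until they are disjoint. Then choose the representatives one at a time, each unlinked to at least a third of what remains of every later set.
\end{proof}

Put $\nu_\chi=\dim V_\chi$, which is the $4$-rank of $\CL^+(K_\chi)$. For a colour $g$, put $E_g=\bigoplus_{\chi(g)=-1}V_\chi^*$. Evaluation at an index $v$ of colour $g$ defines an element $\xi_v\in E_g$, the \emph{pattern} of $v$. Call $L$ \emph{spread} if, for every $g$, every element of $E_g$ is the pattern of at least $r/\log r$ large indices of colour $g$. Write $[a]!=\prod_{i=1}^a(2^i-1)$.

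\begin{lemma}\label{lem:ranks}
As $X\to\infty$, the $\nu_\chi$ converge jointly to independent random variables, each taking the value $\nu$ with probability $\alpha/[\nu]!$. Moreover, $L$ is spread with probability $1-o(1)$. Both statements are uniform in the box and the colouring.
\end{lemma}

\begin{proof}
We may assume that the free entries of $L$ are exactly uniform. We use the method of moments, as in \cite{FK}. Fix integers $a_\chi\geq0$. Consider the tuples $x$ of maps $x_\chi\colon S_\chi\to\FF_2^{a_\chi}$ with $x_\chi(v_\chi)=0$, and let $Y$ be their number. Call $x$ \emph{independent} if the image of each $x_\chi$ spans. We compute the expected number of independent $x$ such that, for all $\chi$, the coordinates of $x_\chi$ lie in $V_\chi$. Detecting this condition with a second tuple $x'$, we find that the expectation is
\[
\frac1Y\sum_{x\text{ independent}}\ \sum_{x'}\EE(-1)^{\sum_{\{v,v'\}}L_{vv'}Q_{vv'}},
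\]
where
\[
Q_{vv'}=\sum_{\chi:\,v,v'\in S_\chi}\bigl(x_\chi(v)+x_\chi(v')\bigr)\cdot\bigl(x'_\chi(v)+x'_\chi(v')\bigr).
\]
Only pairs $(x,x')$ with $Q_{vv'}=0$ for all free entries contribute.

Let $H_\chi=\FF_2^{a_\chi}\oplus\FF_2^{a_\chi}$, with the hyperbolic quadratic form $\mathsf q$ given by the dot product, and let $H_g=\bigoplus_{\chi(g)=-1}H_\chi$. The pair $(x,x')$ assigns to each $v$ a point $z(v)\in H_{g_v}$, and $Y\asymp\prod_v|H_{g_v}|^{1/2}$. If $P_{g'}$ denotes the projection onto the summands that occur in $H_{g'}$, then $Q_{vv'}=\mathsf q(P_{g'}z(v)+P_gz(v'))$ for $v,v'$ of colours $g,g'$.

Taking $g=g'$ shows that the points $z(v)$, for $v$ large of colour $g$, lie in a coset $C_g$ of a maximal totally singular subspace $M_g$. There are $O(1)$ choices for these cosets, and $|C_g|=|H_g|^{1/2}$. The pairs for which some point of some $C_g$ is taken by fewer than $r/\log r$ large indices of colour $g$ therefore number $O(Ye^{-\eta r+O(s)})=o(Y)$. We discard them.

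For the remaining pairs, $\mathsf q(P_{g'}z+P_gz')$ vanishes on $C_g\times C_{g'}$. Hence $P_{g'}M_g$ is orthogonal to $P_gM_{g'}$. The orthogonal complement of $P_{g'}M_g$ in $H_g\cap H_{g'}$ is $M_g\cap H_{g'}$, so
\[
P_gM_{g'}\subseteq M_g\cap H_{g'}\subseteq P_{g'}M_g .
\]
By symmetry these inclusions are equalities. Thus $M_g$ is stable under every $P_{g'}$. The product of the $P_{g'}$ with $\chi(g')=-1$ is the projection onto $H_\chi$. It follows that $M_g=\bigoplus_\chi M_\chi$, where $M_\chi$ is maximal totally singular in $H_\chi$ and does not depend on $g$.

Now let $v$ be any index, small or large, of colour $g$. Then $\mathsf q(P_{g'}z(v)+P_gz')=0$ for all $z'\in C_{g'}$, and this forces $P_{g'}z(v)\in P_gC_{g'}$. So the $\chi$-components of the $z(v)$, for $v\in S_\chi$, lie in a single coset of $M_\chi$. This coset is $M_\chi$ itself, by our normalization at $v_\chi$. Since $x$ is independent, $M_\chi$ is the graph of an alternating matrix $\Omega_\chi$, and $x'_\chi=\Omega_\chi x_\chi$. Conversely, every pair of this form has $Q_{vv'}=0$ for all $v,v'$, and it contributes $1$. The expectation is therefore $\prod_\chi2^{a_\chi(a_\chi-1)/2}+o(1)$.

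Dividing by $\prod_\chi|\mathrm{GL}_{a_\chi}(\FF_2)|$, we see that the mean of $\prod_\chi\binom{\nu_\chi}{a_\chi}_2$ tends to $\prod_\chi1/[a_\chi]!$, where the subscript indicates Gaussian binomial coefficients. In particular the $\nu_\chi$ are tight, and every limit law has these moments. Apply in each variable the identity
\[
\one_{\nu=e}=\sum_{b\geq0}(-1)^b2^{b(b-1)/2}\binom{e+b}e_2\binom\nu{e+b}_2 .
\]
The resulting series of means converges absolutely, and $\sum_b(-1)^b2^{b(b-1)/2}/[b]!=\alpha$ by Euler's identity. This gives the limit law.

For every pair that was not discarded, each possible value of $(x_\chi(v))_{\chi(g)=-1}$ is taken by at least $r/\log r$ large indices of colour $g$. So the expected number of independent $x$ in the kernels that lack this property is $o(1)$. Since the $\nu_\chi$ are tight, we may apply this to bases of the $V_\chi$. This gives the second statement.
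\end{proof}

\section{The higher $2$-power ranks}

Write $R=(R_\chi)_\chi$, and let $R^{[j]}$ be its binary digit of weight $2^j$. For $B=(B^\chi)_\chi$ with $B^\chi\in V_\chi\otimes V_\chi$, put $B\cdot R^{[j]}=\sum_\chi\sum_{v,v'}B^\chi_{vv'}R^{[j]}_{\chi,vv'}$.

\begin{prop}\label{prop:main}
Let $L$ be regular.

\emph{(a)} If $\psi$ has class at least $2$, then $\EE[\one_L\Phi_\psi]$ is negligible.

\emph{(b)} Suppose that $L$ is also spread. Let $\psi$ be arbitrary, let $1\leq j<k$ and $B\neq0$, and let $h$ be a function with $|h|\leq1$. Then $\EE\bigl[\one_L\Phi_\psi\,h(R\bmod2^j)\,(-1)^{B\cdot R^{[j]}}\bigr]$ is negligible.
\end{prop}

\begin{proof}
We first describe $\Phi_\psi$ when $\psi$ has class at most $m$ and $|I|=m\geq2$. Whether $\psi$ is closed depends only on the $y_v$ modulo $F_S^{(m)}$, so by \eqref{eq:Magnus} this is known. The value $\psi(y_\infty)$ depends only on $y_\infty$ modulo $F_S^{(m+1)}$. On $F_S^{(m)}/F_S^{(m+1)}$, which embeds in $\mathfrak n^m/\mathfrak n^{m+1}$, the character $\psi$ is given by a linear functional, and we extend this functional to the larger space. It follows that
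\begin{equation}\label{eq:Phi}
\Phi_\psi=(\text{a known function})\cdot(-1)^{\Theta_\psi},\qquad(-1)^{\Theta_\psi(\lambda)}=\psi\bigl([\tau_{v_1},[\dots,[\tau_{v_{m-1}},\tau_q]]]\bigr),
\end{equation}
where $\Theta_\psi$ is a linear form in the $\mu(\infty w)$ with $w$ a permutation of $I$. For $m\geq3$, the right side of the second formula depends on $v_1,\dots,v_{m-2}$ only through their colours, because $\Pi$ acts on $\Pi_0^{\mathrm{ab}}$ through $G$. If the class of $\psi$ is less than $|I|$, then $\Phi_\psi$ is low.

\medskip\noindent\textbf{Case 1: part (a), and part (b) when $\psi$ has class at least $j+2$.}
Let $m$ be the class of $\psi$. If $|I|=m$, the additional factors in (b) are known, by \eqref{eq:R}. By Lemma~\ref{lem:flip}, it suffices to find an unlinked set $I$ with $\Theta_\psi(\lambda)=1$. We may assume that $\psi$ is closed at some point with matrix $L$.

There are indices $v_1,\dots,v_{m-2}$ for which the formula
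\[
(-1)^{b(x,x')}=\psi\bigl([\tau_{v_1},[\dots,[\tau_{v_{m-2}},[x,x']]]]\bigr)
\]
defines a nonzero alternating form $b$ on $\Pi^{\mathrm{ab}}=\FF_2^S$. The kernel of $\FF_2^S\to G$ is isotropic for $b$, so $b$ has rank at most $2n$. Since $\psi$ is closed,
\begin{equation}\label{eq:closed}
\sum_aL_{qa}\,b(e_a,e_q)=0\qquad\text{for all }q\in S.
\end{equation}
Group the indices $v$ according to the functional $b(e_v,\cdot)$. There are at most $N^2$ groups. Let $Z$ consist of the small indices and of the groups that contain fewer than $r/\log r$ large indices. Every colour occurs outside $Z$.

Suppose that $b$ vanishes on all pairs of indices outside $Z$. Let $a\in Z$, and choose $a'\notin Z$ of the same colour. If $q,q'\notin Z$ have the same colour, then $b(e_a+e_{a'},e_q+e_{q'})=0$ by isotropy. So $b(e_a,e_q)$ depends on $q\notin Z$ only through its colour. By \eqref{eq:closed} and (R2), it is always zero. Hence the $e_q$ with $q\notin Z$ lie in the radical of $b$. They span a complement to an isotropic subspace, or more, so $b=0$, a contradiction.

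There are thus two groups, each containing at least $r/\log r$ large indices, on which $b$ takes the value $1$. By (R1), we can choose $v_{m-1}$ and $q$ from these groups, and replace $v_1,\dots,v_{m-2}$ by large indices of the same colours, so that all are distinct and unlinked. Then $\Theta_\psi(\lambda)=1$.

\medskip
In the two remaining cases $\psi$ has class at most $j+1$, and all indices of $I$ will have one colour $g$. Let $\mathsf B$ be the bilinear form on $E_g$ that is the direct sum of the $B^\chi$ with $\chi(g)=-1$. For a word $w=vuv'$, put $B(w)=\sum_\chi B^\chi_{vv'}$, the sum being over those $\chi$ for which all letters of $w$ lie in $S_\chi$. If all letters of $w$ lie in $I$, then $B(w)=\mathsf B(\xi_v,\xi_{v'})$.

\medskip\noindent\textbf{Case 2: some $B^\chi$ is not symmetric.}
Choose $g$ such that $\mathsf B$ is not symmetric. As $L$ is spread, there are large indices $q$ and $a$ of colour $g$ with $\mathsf B(\xi_q,\xi_a)=1$ and $\mathsf B(\xi_a,\xi_q)=0$. Add large indices $b_1,\dots,b_j$ of colour $g$ and pattern $0$ to obtain a set $I$ of size $j+2$. Then $\one_L$, $\Phi_\psi$ and $R\bmod2^j$ are low. By \eqref{eq:R}, $B\cdot R^{[j]}$ is a low function plus $\sum_u\langle y_q,ua\rangle$, where $u$ runs over the permutations of $b_1,\dots,b_j$. The leading term of $z=[\tau_{b_1},[\dots,[\tau_{b_j},\tau_a]]]$ has exactly one monomial ending in $T_a$. So translation by $z$ adds $1$ to this sum, and Proposition~\ref{prop:osc} applies.

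\medskip\noindent\textbf{Case 3: every $B^\chi$ is symmetric.}
We now use an unlinked set $I$ of size $m=j+1$. By \eqref{eq:R}, $R\bmod2^j$ is known, and
\begin{equation}\label{eq:digit}
B\cdot R^{[j]}\approx\sum_{|w|=m}B(w)\mu_1(w)+\sum_{|w|=m+1}B(w)\mu(w),
\end{equation}
where both sums are over full words in $S$.

We claim that, in the second sum, the words with distinct end letters contribute a known function. These words come in pairs $\{w,\bar w\}$, and $B(w)=B(\bar w)$. If all letters of $w$ lie in $I$, then $\mu(w)+\mu(\bar w)\approx0$ by Lemma~\ref{lem:rec}(b). For the other words, choose one permutation $w'$ of $I$ from each pair $\{w',\bar w'\}$. By Lemma~\ref{lem:rec}(b) again, their contribution is
\[
\approx\sum_{w'}\sum_{t\in I}W_{w',t}\sum_{a\in S\setminus I}L_{at}\bigl(B(w'_{a,-})+B(w'_{a,+})\bigr),
\]
where $w'_{a,-}$ and $w'_{a,+}$ arise by inserting $a$ just before and just after $t$. If $t$ is not an end letter of $w'$, the two values of $B$ agree. If the end letters of $w'$ are $t$ and $v$, the inner sum is
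\[
\sum_{\chi(g)=-1}\ \sum_{a\in S_\chi\setminus I}L_{at}\bigl(B^\chi_{av}+B^\chi_{tv}\bigr).
\]
Since $I$ is unlinked, we may extend the sum to all $a\in S_\chi$. It then vanishes, because the columns of $B^\chi$ lie in $V_\chi$. This proves the claim.

The words left in the second sum of \eqref{eq:digit} have the form $vuv$ with $v\in I$. If $\mathsf B(\xi_q,\xi_q)=0$, then $q$ occurs only once in each of them that has $B(vuv)\neq0$. In that situation the function in (b) is $\one_L$ times a known function times $(-1)^\Theta$, where
\[
\Theta=\Theta_\psi+\sum_{w=vuv'}\mathsf B(\xi_v,\xi_{v'})\,\mu_1(w)+\sum_{w=vuv}\mathsf B(\xi_v,\xi_v)\,\mu(w)
\]
is a linear form of the kind considered in Lemma~\ref{lem:flip}. It remains to choose $I$. Take $g$ with $\mathsf B\neq0$. By spreadness and (R1), we can find unlinked large indices of colour $g$ with any prescribed patterns.

Suppose that $m\geq3$, and pick $\xi,\xi'\in E_g$ with $\mathsf B(\xi,\xi')=1$. Give $v_{m-1}$ the pattern $\xi'$, and give $v_2,\dots,v_{m-2},q$ the pattern $0$. Exactly one monomial of $\lambda'$ ends in $T_{v_{m-1}}$, so
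\[
\Theta(\lambda)=\Theta_\psi(\lambda)+\mathsf B(\xi_{v_1},\xi').
\]
Take two candidates for $v_1$, with patterns $\xi$ and $0$, both unlinked to the other indices. They give the same value of $\Theta_\psi(\lambda)$, so one of them gives $\Theta(\lambda)=1$.

Suppose that $m=2$ and that $\mathsf B$ is not alternating. Take $\xi_q=0$ and $\mathsf B(\xi_{v_1},\xi_{v_1})=1$. Then the second alternative of Lemma~\ref{lem:flip} holds.

Finally, suppose that $m=2$ and that $\mathsf B$ is alternating. Then $\Theta(\lambda)=\Theta_\psi(\lambda)+\mathsf B(\xi_{v_1},\xi_q)$. Take three unlinked indices $a,a',a''$ with $\mathsf B(\xi_a,\xi_{a'})=1$ and $\xi_{a''}=0$, and sum over the three pairs among them. The values $\Theta_\psi(\lambda)$ add up to zero, since $\psi$ kills $[\tau_a\tau_{a''},\tau_{a'}\tau_{a''}]\in[\Pi_0,\Pi_0]$. The values of $\mathsf B$ add up to $1$. So $\Theta(\lambda)=1$ for one of the pairs.
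\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}

\subsection{The density in a box}

Fix a good box and a balanced colouring, and let $\omega$ be either of $\omega^\pm$. For $1\leq j\leq k$, let $\omega_j(R)$ be the average of $\omega$ over all tuples of matrices congruent to $R$ modulo $2^j$. These averages are invariant under left and right multiplication by invertible matrices. In particular, for $1\leq j<k$, the value $\omega_{j+1}(R+2^jE)$ is unchanged if $E$ is replaced by $E+E_1R+RE_2$. The Fourier transform in $E\bmod 2$ is therefore supported on $\bigoplus_\chi V_\chi\otimes V_\chi$, and its constant term is $\omega_j(R)$. On the points with matrix $L$, we obtain
\begin{equation}\label{eq:expand}
\omega=\omega_1+\sum_{j=1}^{k-1}\sum_{B\neq0}h_{j,B}(R\bmod2^j)\,(-1)^{B\cdot R^{[j]}},\qquad|h_{j,B}|\leq1 .
\end{equation}

Here $\omega_1=\prod_\chi e_k^\pm(\nu_\chi)$, for numbers $e_k^\pm(\nu)\in[0,1]$ that we now describe. A Haar-random lift of a matrix of corank $\nu$ modulo $2$ has the same cokernel as $2E$, where $E$ is a Haar-random $\nu\times\nu$ matrix over $\ZZ_2$. Therefore
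\[
\lim_{k\to\infty}e_k^\pm(\nu)=2^{-\nu}\,\EE|\det E|_2=2^{-\nu}\prod_{i=1}^\nu\frac{1-2^{-i}}{1-2^{-i-1}}=\frac1{2^{\nu+1}-1}.
\]
Put $a_k^\pm=\sum_\nu\alpha\,e_k^\pm(\nu)/[\nu]!$. Then $a_k^\pm\to\sum_{\nu\geq0}\alpha/[\nu+1]!=1-\alpha$ as $k\to\infty$.

Let $L$ be regular. By Proposition~\ref{prop:main}(a), $\EE[\one_L\mathcal T]=2^{r-n}\EE[\one_L]$ up to a negligible error. As $\mathcal T\geq0$ and $0\leq\omega\leq1$, this also bounds $\EE[\one_L\omega\mathcal T]$. If $L$ is spread as well, then \eqref{eq:expand} and Proposition~\ref{prop:main} give
\[
\EE[\one_L\,\omega^\pm\mathcal T]=2^{r-n}\,\EE[\one_L]\prod_\chi e_k^\pm(\nu_\chi),
\]
again up to a negligible error. We sum over the regular $L$, using Lemmas~\ref{lem:sandwich} and~\ref{lem:ranks}. By Proposition~\ref{prop:upper} and Lemma~\ref{lem:regular}, the matrices that are not regular contribute only $O(e^{-\eta r+O(s)}2^{-(N/2-1)r})$ to $\PP(\mathcal N)$. Since $C_N2^{-n}=4^{N-n-1}$, we conclude that
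\begin{equation}\label{eq:boxdensity}
(a_k^-)^{N-1}+o(1)\leq\frac{\PP(\mathcal N)}{4^{N-n-1}\,2^{-(N/2-1)r}}\leq(a_k^+)^{N-1}+o(1).
\end{equation}

Next let $\mathcal N'$ be the event that every $K_\chi$ has a unit of norm $-1$. We show that $\PP(\mathcal N')$ lies between the same two bounds. Here we can discard at once all $L$ that are not both regular and spread. Applying Lemma~\ref{lem:sandwich} with $n=1$ to each $K_\chi$, we see that $\one_{\mathcal N'}$ lies between the two quantities
\[
\omega^\pm\prod_\chi2^{1-|S_\chi|}\sum_{(\psi_\chi)}\prod_\chi\Phi_{\psi_\chi},
\]
where $\psi_\chi$ runs over the characters of $P_\chi$ of order dividing $2^{k+1}$. The tuples of genus characters contribute $\omega^\pm$.

For a general tuple, let $m$ be the largest class among the $\psi_\chi$, and let $\psi$ be the product of their pullbacks to $\Pi_0$. Then \eqref{eq:Phi} holds for $\prod_\chi\Phi_{\psi_\chi}$, and Cases~2 and~3 apply to this product without change. In Case~1 we have $m\geq2$, and we choose $I$ as follows. Write $\psi_\chi^{2^{m-1}}=(-1)^{x_\chi}$ with $x_\chi\in\FF_2^{S_\chi}$ and $x_\chi(v_\chi)=0$. The $x_\chi$ are not all zero, and they lie in $V_\chi$ if the $\psi_\chi$ are closed. For indices of a single colour $g$ we have
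\[
\Theta_\psi(\lambda)=\sum_{\chi(g)=-1}\bigl(x_\chi(v_{m-1})+x_\chi(q)\bigr).
\]
By spreadness and (R1), this equals $1$ for a suitable $g$ and a suitable unlinked $I$. The computation leading to \eqref{eq:boxdensity} now gives
\begin{equation}\label{eq:boxsub}
(a_k^-)^{N-1}+o(1)\leq\PP(\mathcal N')\leq(a_k^+)^{N-1}+o(1).
\end{equation}

\subsection{Computation of densities}

Each field corresponds to $|\mathrm{GL}_n(\FF_2)|$ colourings of its ramified primes. In a good box, all but a proportion $O(e^{-\eta r})$ of the $(N-1)^r$ maps $S\to G\setminus\{1\}$ are balanced colourings. By Proposition~\ref{prop:upper} and $s=o(r)$, the other colourings do not affect the asymptotic count of fields satisfying $\mathcal N$. Trivially they do not affect the count for $\mathcal N'$.

By the Selberg--Delange method \cite[Chapters II.5 and II.6]{Ten}, the number of conductors in $\sF_r(X)$ is at least $X(\log X)^{-C}$, where $C$ depends only on $A$. Also $2^{Nr}\leq(\log X)^{NA}$. So if $A_1$ is large enough, Lemma~\ref{lem:good} allows us to ignore the conductors outside good boxes. We sum \eqref{eq:boxdensity} and \eqref{eq:boxsub} over the good boxes and balanced colourings, and then let $X\to\infty$ and $k\to\infty$, in that order. This proves Theorem~\ref{thm2}.

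To deduce Theorem~\ref{thm1}, let $f$ run over the integers $f_0$ and $8f_0$, where $f_0$ is a product of distinct primes congruent to $1$ modulo $4$. Let $r(f)$ be the number of primes dividing $f$. If $A$ is large enough, the Hardy--Ramanujan inequality shows that the sum of $N^{r(f)}$ over those $f\leq X$ with $r(f)\notin[\ell/A,A\ell]$ is $O(X(\log X)^{\beta/2-1})$. In the remaining range we apply Theorem~\ref{thm2}. Since $(N-1)2^{-(N/2-1)}=2\beta$, the number of fields in Theorem~\ref{thm1} is
\[
(1+o(1))\,\frac{4^{N-n-1}(1-\alpha)^{N-1}}{|\mathrm{GL}_n(\FF_2)|}\sum_{f\leq X}(2\beta)^{r(f)}+O\bigl(X(\log X)^{\beta/2-1}\bigr).
\]
Finally, the Selberg--Delange method gives
\[
\sum_{f\leq X}(2\beta)^{r(f)}\sim\frac{1+\beta/4}{\Gamma(\beta)}\prod_p\Bigl(1-\frac1p\Bigr)^\beta\Bigl(1+\frac{2\beta\,\one_{p\equiv1\bmod4}}p\Bigr)\,X(\log X)^{\beta-1},
\]
and Theorem~\ref{thm1} follows. \qed

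\end{document}
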